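# A universal slope bound for the Chen–Yang volume conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Chen–Yang volume conjecture for every Dehn filling of every fundamental shadow link complement along slopes of length at least 6300. The bound does not depend on the link. Slopes may be rational, cusps may be left unfilled, and the volume lost in the filling may be arbitrarily large. We also prove the conjecture for every compact orientable 3-manifold with an ideal triangulation whose edges all have valence at least 6300.

## 1. Introduction

Let $r$ be odd. Let $Z_r$ and $TV_r$ be the $SO(3)$ Reshetikhin–Turaev and Turaev–Viro invariants at $e^{2\pi i/r}$, normalized as in [S]. Chen and Yang [CY] conjectured that every finite-volume hyperbolic 3-manifold, whether closed, cusped or with totally geodesic boundary, satisfies
$$\lim_{r\to\infty}\frac{2\pi}{r}\log|TV_r(M)|=\operatorname{Vol}(M).\tag{CY}$$

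A *fundamental shadow link complement* $N$ is glued from $c$ blocks along thrice-punctured spheres [CT]. A block consists of two regular ideal octahedra glued along four alternate faces. It has six annular cusps, which we call *slots*. The $k$-th cusp of $N$ is made of $\nu_k$ slots. It has a preferred basis $\mu_k,\lambda_k$ and a mutation integer $\iota_k$ [WY1, §2.4]. For a slope $p\mu_k+q\lambda_k$ with $q\ge1$, put
$$P=p+\tfrac12q\iota_k,\qquad \text{length}=\sqrt{4P^2+q^2\nu_k^2}.$$
This is the Euclidean length on the cusp section tiled by unit squares. The meridian has length 2.

### Previous results

Conjecture (CY) holds for $N$ itself [BDKY] and for hyperbolic fillings of the figure-eight knot [O, WY3]. The best results I know for fillings of a general $N$, and for geodesic boundary, are the following.

* Shen [S] proved (CY), with a complete asymptotic expansion, for closed integral fillings with $\min_k|P_k|>P_0(N)$.
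* Meng, Wu, Yang and Yang [MWYY] independently proved it for closed integral fillings with $\operatorname{Vol}(M)>\operatorname{Vol}(N)-\delta(N)$, together with a version for cone manifolds. They remark that their method extends to rational and partial fillings under the same volume hypothesis.
* Meng, Wu and Yang [MWY] proved (CY) for manifolds with geodesic boundary that have an ideal triangulation with exactly one edge.

The constants $P_0(N)$ and $\delta(N)$ are unspecified and depend on $N$. Both theorems concern fillings whose *total* loss of volume is small.

### New results

Write $\operatorname{Tor}$ for the adjoint Reidemeister torsion of the hyperbolic holonomy, as in [WY2].

**Theorem A.** *Let $N$ be any fundamental shadow link complement. Let $M$ be obtained by filling some or all of its cusps along slopes of length at least $6300$. Then $M$ is hyperbolic and satisfies* (CY). *More precisely:*

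1. *If $M$ is closed, then*
$$Z_r(M)=\zeta_r\,\mathcal A\,e^{\frac r{4\pi}(\operatorname{Vol}(M)+i\operatorname{CS}(M))}\bigl(1+O(r^{-1})\bigr),$$
*where $\zeta_r^8=1$ and $\mathcal A$ is a constant with $|\mathcal A|=|\operatorname{Tor}(M)|^{-1/2}$.*
2. *If $M$ has $d_0\ge1$ cusps, then for a constant $C>0$,*
$$TV_r(M)=C\,r^{d_0/2}e^{\frac r{2\pi}\operatorname{Vol}(M)}\bigl(1+O(r^{-1})\bigr).$$

In particular, one may take $P_0(N)=3150$ for every $N$ in Shen's theorem.

**Theorem B.** *Let $M$ be a compact connected orientable 3-manifold with an ideal triangulation whose edges all have valence at least $6300$. Let $DM$ be its double. Then*
$$|TV_r(M)|=\Bigl(\frac{r^{3/2}}{4\pi}\Bigr)^{\chi(M)}\frac{e^{\frac r{2\pi}\operatorname{Vol}(M)}}{\sqrt{|\operatorname{Tor}(DM)|}}\bigl(1+O(r^{-1})\bigr).$$

Such an $M$ is known to be hyperbolic with geodesic boundary [CFMP]. In both theorems the error term depends on $M$ and has a complete asymptotic expansion in $1/r$.

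**Corollary C.** *Conjecture* (CY) *holds for:*

1. *every filling of $N$ along non-meridional slopes, if all $\nu_k\ge6300$;*
2. *every finite cover of a manifold in Theorem B, and the double of every such cover. These doubles include sequences of fillings with $\operatorname{Vol}(N)-\operatorname{Vol}(M)\to\infty$ and injectivity radius bounded below;*
3. *the complement of every knot or link obtained from an octahedral fully augmented link by replacing each crossing circle by a twist region with at least $12600$ crossings;*
4. *a proportion at least $0.009$ of all oriented gluings of $n$ truncated tetrahedra, for large $n$.*

The constant 6300 is not optimized. Shorter slopes and cone manifolds are not treated.

### Method

As in [CM, S, MWYY, MWY], cancellation in the state sum comes from a reflection symmetry of the $6j$-symbol. We write each symbol as an even holomorphic function plus an exponentially small error. The new point is to estimate the effect of each error locally, as in a Peierls argument. An error in one block spoils the cancellation in at most six cusps. It therefore only has to be compared with the volume lost at those six.

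This requires a majorant for the volume that separates the variables (§3), an explicit error exponent (§4), a contour formula for rational fillings (§5), and a uniform deformation of the hyperbolic structure (§7).

## 2. Conventions and state sums

Put
$$h=\frac{2\pi}r,\qquad \rho=\frac15,\qquad \eta=\frac1{100},\qquad \varepsilon=\frac1{1000}.$$
We write $X\lesssim Y$ if $|X|\le Cr^CY$ for large $r$, with $C$ independent of $r$ and of all summation and integration variables. We write $X\simeq Y$ if $X/Y=\zeta_r(1+O(h))$, where $\zeta_r^8=1$ and the last factor has a complete expansion in $h$.

The Lobachevsky function is $\Lambda(t)=\frac12\sum_{n\ge1}n^{-2}\sin 2nt$ for real $t$. It extends to $0<\Re t<\pi$ by $\Lambda'=-\log(2\sin t)$. Put $v_8=8\Lambda(\pi/4)$.

A *color* is a number $a\in\{0,2,\dots,r-3\}$. Its *angle* $\theta(a)=(a+1)h-\pi$ is an odd multiple of $h/2$ in $(-\pi,\pi)$. Put $[n]=\sin nh/\sin h$ and $D_r=\sqrt r/(2\sin h)$.

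The letter $f$ ranges over the triples $123,156,246,345$, and $g$ over $1245,1346,2356,\emptyset$. For six colors put $T_f=\frac12\sum_{j\in f}a_j$ and $Q_g=\frac12\sum_{j\in g}a_j$, except that $Q_\emptyset=r-2$. The $6j$-symbol is zero unless $\max T_f\le\min Q_g$. In that case it is
$$\tau=i^{-\sum a_j}\prod_f\Delta_f\sum_{z=\max T_f}^{\min Q_g}\frac{(-1)^z[z+1]!}{\prod_f[z-T_f]!\prod_{g\ne\emptyset}[Q_g-z]!},\qquad \Delta_f^2=\frac{\prod_{j\in f}[T_f-a_j]!}{[T_f+1]!}.$$
In our state sums the triples are identified in pairs. Hence the product of all the symbols is real, and we may use any square root $\Delta_f$ that depends only on the three colors. We take $\Delta_f=i^{T_f+(r+1)/2}|\Delta_f|$ whenever this is a square root, and set
$$J=(-1)^{(r+1)/2}D_r\,\tau .$$

On functions of one color, let $\mathsf T$ be multiplication by $e^{\pi ia(a+2)/r}$. Let $\mathsf S$ be the orthogonal matrix $\frac2{\sqrt r}\sin\bigl((a+1)(a'+1)h\bigr)$, and let $e_0$ be the indicator of the color $0$. For $p/q=n_1-1/(n_2-\cdots-1/n_s)$ define
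$$w(a)=(-1)^{\iota a/2}e^{\pi i\iota a(a+2)/(2r)}\,(\mathsf T^{n_1}\mathsf S\cdots\mathsf T^{n_s}\mathsf S\,e_0)(a).\tag{2.1}$$
Then $|w|\le1$.

Color the cusps of $N$, and let $\mathbf a_b$ be the six colors in block $b$. The shadow formula [C; WY1, Prop. 2.6] and surgery on chains of unknots give, for a closed filling,
$$Z_r(M)\simeq\sum_{\mathbf a}\prod_kw_k(a_k)\prod_bJ(\mathbf a_b),\qquad TV_r(M)=|Z_r(M)|^2.\tag{2.2}$$
The omitted factor is a sign times a fixed power of $e^{-\pi i((r+1)/4+3/r)}$. For a partial filling, [BDKY, §5] gives
$$TV_r(M)=\sum_{\mathbf a_{\rm unfilled}}\Bigl|\sum_{\mathbf a_{\rm filled}}\prod_{k\ \rm filled}w_k(a_k)\prod_bJ(\mathbf a_b)\Bigr|^2.\tag{2.3}$$
For an ideal triangulation with edges $k$ and tetrahedra $b$,
$$TV_r(M)=\sum_{\mathbf a}\prod_k[a_k+1]\prod_b\tau(\mathbf a_b).\tag{2.4}$$
The invariant of [CY], which uses all integer colors, differs from this one by a power of 2 independent of $r$ [DKY, Thm. 2.9].

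## 3. The volume function

Let $G(\theta)$ be the symmetric $4\times4$ matrix with diagonal entries $1$ and entries $-\cos\theta_1,\dots,-\cos\theta_6$ in positions $12,13,23,34,24,14$. Each triple $f$ determines a principal $3\times3$ submatrix $G_f$. Put
$$\mathcal D=\Bigl\{\theta\in\mathbb R^6:\sum_{j\in f}|\theta_j|<\pi\text{ for all }f\Bigr\}.$$
For $\theta\in\mathcal D$, let $V(\theta)$ be the volume of the truncated hyperideal tetrahedron with dihedral angles $|\theta_j|$. Then $V(0)=v_8$. For positive angles, Schläfli's formula and the law of cosines give
$$dV=-\frac12\sum_j\ell_j\,d\theta_j,\qquad \sinh\ell_j=\sin\theta_j\sqrt{\frac{-\det G}{\det G_f\det G_{f'}}},\tag{3.1}$$
where $f,f'$ are the triples containing $j$.

Thus $V$ decreases in each $|\theta_j|$. If only $\theta_j$ is nonzero, (3.1) gives $\sinh(\ell_j/2)=\tan(\theta_j/2)$, so $\ell_j\ge\theta_j$. Therefore
$$V(\theta)\le v_8-\tfrac14\max_j\theta_j^2\qquad(\theta\in\mathcal D).\tag{3.2}$$

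**Lemma 3.1.** *The function $V$ extends holomorphically to the polydisc $|\theta_j|<1/3$ and is even in each variable. Write $\partial_jV=-\frac12\theta_j\kappa_j(\theta)$. Then $|\kappa_j-1|<10^{-5}$ on the closed polydisc of radius $\varepsilon$. For $\theta,\theta^*$ in the polydisc of radius $0.21$,*
$$\Re V(\theta)\le\Re V(\theta^*)+\sum_jm_j(\theta_j),\tag{3.3}$$
*where*
$$m_j(t)=-\tfrac14\Re\bigl[\kappa_j(\theta^*)(t^2-\theta_j^{*2})\bigr]+2|t^2-\theta_j^{*2}|^2 .$$

*Proof.* Let $|\theta_j|\le1/3$ and $s_j=\sin^2(\theta_j/2)$, so $|s_j|<0.029$. Write $G=G_0+2Y$ with $G_0=G(0)$. The matrix $G_0/2$ is symmetric and orthogonal, and $\|Y\|\le0.087$. We have
$$-\frac{\det G}{16}=\det\bigl(I+\tfrac12G_0Y\bigr),\qquad -\frac{\det G_f}4=\Bigl(1-\sum_{j\in f}s_j\Bigr)^2-4\prod_{j\in f}s_j .$$
The logarithms of these two quantities and of $\sin\theta_j/\theta_j$ have modulus at most $0.365$, $0.201$ and $0.019$, respectively. So the expression for $\sinh\ell_j$ in (3.1) equals $\theta_je^{\xi}$ with $|\xi|<\log\frac32$.

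For $|z|\le\frac12$ we have $|z^{-1}\operatorname{arsinh}z-1|\le\frac\pi3-1$. Hence $\kappa_j=\ell_j/\theta_j$ is a holomorphic function of $y=(\theta_1^2,\dots,\theta_6^2)$ on $|y_l|\le1/9$, and $|\kappa_j-1|<0.6$ there. The form $-\frac14\sum\kappa_j\,dy_j$ is closed, because it is closed for positive $y$. Its primitive extends $V$.

Schwarz's lemma gives $|\kappa_j-1|\le5.4\max|y_l|$. On $|y_l|\le0.21^2$, Cauchy's estimate along complex lines gives $\sum_l|\partial\kappa_j/\partial y_l|\le0.6/0.067<9$. So the Hessian of $V$ in $y$ has norm at most $9/4$ there. Taylor's formula in $y$ gives (3.3). ∎

## 4. One $6j$-symbol

Let $\mathcal R=\{t:|\Re t|<0.201,\ |\Im t|<\varepsilon\}$. In this section a quantity is *negligible* if it is $\lesssim e^{(v_8-\eta)/h}$.

**Proposition 4.1.** *There are holomorphic functions $A_h$ on $\mathcal R^6$, even in each variable, such that*
$$J(\mathbf a)-\mathbf 1_{[-\rho,\rho]^6}(\theta)\,A_h(\theta)\,e^{V(\theta)/h}$$
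*is negligible, uniformly over all six-tuples of colors $\mathbf a$ with angles $\theta$. The $A_h$ have a uniform complete expansion in $h$, whose leading term satisfies $A_0^2=1/(8\sqrt{-\det G})$.*

We will use a standard sampling argument twice.

**Lemma 4.2.** *Fix $I=[-x_0,x_0]$. Let $\varphi=\varphi_h$ be holomorphic near the rectangle $|x|\le x_0+2h$, $|y|\le\eta$. Suppose that $\varphi(x+iy)\lesssim e^{(v_8+2|y|)/h}$ there, and that $\varphi(x+iy)\lesssim e^{(v_8-\eta+2|y|)/h}$ where $|x|\ge x_0$.*

*(a) For every coset $X$ of $h\mathbb Z$ in $\mathbb R$, the difference $h\sum_{X\cap I}\varphi-\int_I\varphi$ is negligible.*

*(b) If $\varphi$ is negligible on $h\mathbb Z\cap I$, it is negligible on $I$.*

*Proof.* In (b) put $X=h\mathbb Z$. Take the rectangle of half-height $\eta$ whose vertical sides lie midway between points of $X$, at distance between $h$ and $2h$ from $I$. Its real points outside $I$ contribute negligibly. Since $\pi-2>1$, the function $\varphi(\zeta)e^{-\pi|y|/h}$ is negligible on its boundary, where $y=\Im\zeta$.

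For (a), choose $\xi\in X$ and integrate $\varphi$ around the boundary against
$$\tfrac1{2i}\cot\bigl(\pi(\zeta-\xi)/h\bigr)=-\tfrac12\operatorname{sgn}y+O(e^{-2\pi|y|/h}).$$
The residues give the sum, and the term $-\frac12\operatorname{sgn}y$ gives the integral.

For (b), let $x\in I$ and integrate $\varphi(\zeta)\sin(\pi x/h)/\bigl((\zeta-x)\sin(\pi\zeta/h)\bigr)$. The integral is negligible. The residues express $\varphi(x)$ through the values $\varphi(nh)$, with coefficients of modulus at most 1. ∎

### Proof of Proposition 4.1

**Step 1: the summand.** Put
$$\alpha_f=h(z-T_f+\tfrac14),\qquad \beta_g=h(Q_g-z+\tfrac14).$$
These eight numbers are positive and sum to $2\pi$. With $u=\frac14\sum\alpha_f-\frac\pi4$ they are
$$\alpha_f=\tfrac\pi4+u+d_f,\qquad\beta_g=\tfrac\pi4-u+d_g,$$
$$d_f=\tfrac14\Bigl(\sum_{j\notin f}\theta_j-\sum_{j\in f}\theta_j\Bigr),\qquad d_g=\tfrac14\Bigl(\sum_{j\in g}\theta_j-\sum_{j\notin g}\theta_j\Bigr).$$
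As $z$ varies, $u$ runs through a coset of $h\mathbb Z$. Direct expansion gives
$$\sum d_f=\sum d_g=0,\qquad \sum d_f^2+\sum d_g^2=\tfrac12\sum\theta_j^2.\tag{4.1}$$

The sixteen pairs $(f,g)$ split into four perfect matchings, one for each triple $\{j,l,m\}$; see the table in [S, §D.1]. In that matching the sums $\alpha_f+\beta_g$ are
$$\tfrac\pi2+\tfrac12(\pm\theta_j\pm\theta_l\pm\theta_m),\quad\text{with an odd number of minus signs.}\tag{4.2}$$
So $\theta\in\mathcal D$ exactly when all sixteen sums lie in $(0,\pi)$.

Let $\{n\}=\prod_{l=1}^n|2\sin lh|$. Since $\{n\}\{r-1-n\}=r$, the $z$-th term of $J$ has modulus
$$r^{-1/2}\,\frac{\prod_{f,g}\{Q_g-T_f\}^{1/2}}{\prod_f\{z-T_f\}\prod_g\{Q_g-z\}}.\tag{4.3}$$
The standard estimate $\log\{n\}=-\Lambda(nh)/h+O(\log r)$ is uniform for $0\le n<r$ [BDKY]. Hence (4.3) is $\lesssim e^{S(\theta,u)/h}$, where
$$S(\theta,u)=\sum_f\Lambda(\alpha_f)+\sum_g\Lambda(\beta_g)-\frac12\sum_{f,g}\Lambda(\alpha_f+\beta_g).$$

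We quote two facts about $\theta\in\mathcal D$ [C; S, Appendix B and §4.1]. On the interval where all $\alpha_f,\beta_g$ are positive,
$$S_{uu}\le-8,\qquad \max_uS(\theta,u)=S(\theta,u_*(\theta))=V(\theta),\tag{4.4}$$
with $u_*$ an interior point. The second fact is the Murakami–Yano–Ushijima volume formula. By (3.2) and $\rho^2/4=\eta$, the symbol $J$ is negligible for $\theta\in\mathcal D\setminus[-\rho,\rho]^6$.

**Step 2: angles outside $\mathcal D$.** We adapt an argument of [BDKY] to get an explicit gap. Write
$$S=\sum\Lambda(\alpha_f)+\sum\Lambda(\beta_g)+\sum_fN_f,$$
where $N_f$ is $-\frac12$ times the sum of $\Lambda$ over the four numbers (4.2). The Fourier series of $\Lambda$ gives
$$N_{\{j,l,m\}}=\sum_{n\ge1}(-1)^{n+1}n^{-2}\sin n\theta_j\sin n\theta_l\sin n\theta_m .$$
This is odd in each angle. For positive angles $\pi-A,\pi-B,\pi-C$ it equals
$$\sum_{n\ge1}\frac{\sin nA\sin nB\sin nC}{n^2}=\frac14\int_{|B-C|}^{\min(B+C,\,2\pi-B-C)}\log\left|\frac{\sin\frac{A+t}2}{\sin\frac{A-t}2}\right|dt\ \ge0 .$$
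So $N_f\le0$ whenever $\prod_{j\in f}\theta_j<0$.

Suppose that $J\ne0$ and $\theta\notin\mathcal D$. The numbers (4.2) are positive, so a triple with positive product satisfies $\sum_{j\in f}|\theta_j|<\pi$. Hence some triple has negative product. The four products multiply to $\prod\theta_j^2>0$, so at least two are negative. Discarding these two $N_f$ bounds $S$ by the mean of two sums of the form
$$\sum_{(f,g)\text{ in a matching}}D(\alpha_f,\beta_g),\qquad D(\alpha,\beta)=\Lambda(\alpha)+\Lambda(\beta)-\Lambda(\alpha+\beta).$$

Put $c_0=\frac12\log2$ and $\tilde D=D-\frac14v_8-c_0(\alpha+\beta-\frac\pi2)$. Over a matching, $\sum D=v_8+\sum\tilde D$. We bound $\tilde D$ for $\alpha,\beta>0$.

* On $\alpha+\beta\le\pi$, the function $D$ is the volume of an ideal tetrahedron and is concave. At $(\frac\pi4,\frac\pi4)$, both $\tilde D$ and its gradient vanish. So $\tilde D\le0$.
* On the part of this triangle where $\alpha=\frac\pi2$, we have $D=\Lambda(\beta)+\Lambda(\frac\pi2-\beta)\le\frac14v_8-(\beta-\frac\pi4)^2$. So $\tilde D\le(c_0^2-\pi c_0)/4<-0.2$. By concavity and symmetry, this bound holds in the triangle whenever $\max(\alpha,\beta)\ge\frac\pi2$.
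* On $\alpha+\beta\ge\pi$, the bound $D\le3\Lambda(\pi/3)<1.02$ gives $\tilde D<-0.2$.

Since $\theta\notin\mathcal D$, some $\alpha_f+\beta_g\ge\pi$. So every matching contains an argument that is at least $\pi/2$. Thus $S<v_8-0.2$, and $J$ is negligible.

**Step 3: from the sum to an integral.** Let $F_h(t)=S_{\mathsf b}\bigl((t+h/2)/(\pi\mathsf b)\bigr)$, where $S_{\mathsf b}$ is the double sine function and $\mathsf b^2=2/r$. We use these standard properties [S, §§A.1, A.3]. On $0<\Re t<\pi$, the function $F_h$ is holomorphic and nonzero, and it is positive for real $t$. It satisfies
$$F_h(t+\tfrac h2)=2\sin t\,F_h(t-\tfrac h2),\qquad F_h(t)F_h(\pi-t)=1.\tag{4.5}$$
On compact subsets, $\log F_h=-\Lambda/h+O(h)$, with a complete expansion. Define
$$K_h(\theta,u)=\frac{\prod_{f,g}F_h(\alpha_f+\beta_g)^{1/2}}{\prod_fF_h(\alpha_f+\frac h4)\prod_gF_h(\beta_g+\frac h4)},\qquad B_h(\theta)=\frac1{\sqrt{2\pi h}}\int_{-1/3}^{1/3}K_h(\theta,u)\,du .$$

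Suppose $\theta\in[-\rho,\rho]^6$. The only factorials in $\tau$ with argument above $r/2$ are $[T_f+1]!$ and $[z+1]!$. Such a factorial $[n]!$ has sign $(-1)^{n-(r-1)/2}$. With our choice of $\Delta_f$, every term of $J$ is therefore positive, and (4.3) gives $J=r^{-1/2}\sum_uK_h(\theta,u)$.

Now let $|\Re\theta_j|\le0.201$ and $|\Re u|\le0.334$. The real parts of the $\alpha_f,\beta_g$ lie in $[0.149,1.422]\subset(0,\frac\pi2)$, and those of the sixteen sums lie in $[1.26,1.88]$. So $K_he^{-S/h}$ has a locally uniform complete expansion, and $|\Lambda''|=|\cot|\le7$ at all 24 arguments. If their imaginary parts have modulus at most $y$, Taylor's formula gives
$$|\Re S(\theta,u)-S(\Re\theta,\Re u)|\le56y^2.\tag{4.6}$$

For real $\theta$ in this range, expand $S_u(\theta,0)$ about the arguments $\pi/4$. Using (4.1) and $|\Lambda'''|\le5$, we get $|S_u(\theta,0)|\le\frac54\sum\theta_j^2<0.31$. Then (4.4) gives
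$$|u_*|\le0.04,\qquad S(\theta,u)\le V(\theta)-0.1\quad\text{for }|u|\ge0.2.\tag{4.7}$$
So the terms of $J$ with $|u|>1/3$ are negligible. By (4.6) and (4.7), Lemma 4.2(a) applies to the rest. Hence $J-B_h(\theta)$ is negligible for $\theta\in[-\rho,\rho]^6$.

**Step 4: reflection.** Let $\theta=(x,\theta')\in[-\rho,\rho]^6$. We claim that $B_h(x,\theta')-B_h(-x,\theta')$ is negligible. Related exact identities for finite sums appear in [MWY].

First let $x=nh$ with $n\ge1$ an integer. The variable $\theta_1$ occurs with coefficient $-\frac14$ in $\alpha_{123},\alpha_{156},\beta_\emptyset,\beta_{2356}$. Let $\alpha^1,\alpha^2,\beta^1,\beta^2$ be the values of these four at $\theta_1=0$. They sum to $\pi$. Put
$$U_\pm(u)=\frac{\prod_{s,t}F_h(\alpha^s+\beta^t\pm\frac x2)^{1/2}}{\prod_sF_h(\alpha^s+\frac{h\pm x}4)\,F_h(\beta^s+\frac{h\pm x}4)}.$$
In the other four arguments $\theta_1$ has coefficient $+\frac14$; define $W_\pm$ from them by the same formula. The eight mixed sums do not involve $\theta_1$ or $u$. So for a positive constant $C=C(\theta',h)$,
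$$K_h(x,\theta',u)=C\,U_-(u)W_+(u),\qquad K_h(-x,\theta',u)=C\,U_+(u)W_-(u).$$

Let $c_l=[n]!/([l]!\,[n-l]!)>0$ and $s_l=(l-\frac n2)h$. Then
$$U_+(u)=\sum_{l=0}^nc_l\,U_-(u+s_l),\qquad W_+(u)=\sum_{l=0}^nc_l\,W_-(u+s_l).\tag{4.8}$$
To prove this, put $\langle t\rangle_l=\prod_{m=0}^{l-1}2\sin(t-mh)$, $X_s=\alpha^s+\frac{(n-1)h}4$ and $Y_s=\beta^s+\frac{(n-1)h}4$. By (4.5), the first identity is equivalent to
$$\sum_{l=0}^nc_l\langle X_1\rangle_{n-l}\langle X_2\rangle_{n-l}\langle Y_1\rangle_l\langle Y_2\rangle_l=\langle X_1+Y_1\rangle_n\langle X_1+Y_2\rangle_n,$$
where $X_1+X_2+Y_1+Y_2=\pi+(n-1)h$. This is the $q$-Pfaff–Saalschütz sum [GR, (II.12)] in base $e^{2ih}$. Its upper parameters are $e^{-2inh},e^{-2iY_1},e^{-2iY_2}$, and its lower parameters are $e^{2i(X_s-(n-1)h)}$. The second identity is proved in the same way.

Since $|s_l|\le0.1$, all terms of (4.8) are positive for $|u|\le1/3$. Using $c_l=c_{n-l}$ and integrating over $[-\frac13,\frac13]$, we get
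$$\int U_-W_+=\sum_lc_l\int U_-(u)W_-(u+s_l)\,du,$$
$$\int U_+W_-=\sum_lc_l\int U_-(u-s_l)W_-(u)\,du .$$
Translation by $s_l$ matches the two $l$-th integrals, except for parts within $0.1$ of the endpoints. By positivity,
$$\Bigl|\int U_-W_+-\int U_+W_-\Bigr|\le\int_{0.2\le|u|\le1/3}(U_-W_++U_+W_-).$$
Together with (4.7), this proves the claim for $x\in h\mathbb Z$.

By (3.2), (4.4) and (4.6), Lemma 4.2(b) applies to $B_h(\zeta,\theta')-B_h(-\zeta,\theta')$ with $x_0=\rho$. This proves the claim for all $x$. By tetrahedral symmetry it holds for each variable. So on $[-\rho,\rho]^6$ we may replace $B_h$, with negligible error, by its average over all 64 sign changes. Define $A_he^{V/h}$ to be this average.

**Step 5: the expansion.** Let $\theta\in\overline{\mathcal R}^6$ and $x=\Re\theta$. On the disc $|u-u_*(x)|\le0.01$, the eight arguments have real parts in $[0.42,1.15]$ and imaginary parts of modulus at most $0.012$. In that range $|\cot|\le2.3$ and $\Re\cot\ge0.4$. So on the boundary circle,
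$$|S_u(x,u)|\ge0.032>8\cdot2.3\cdot0.0015\ge|S_u(\theta,u)-S_u(x,u)|.$$
By Rouché's theorem, $S_u(\theta,\cdot)$ has a unique zero $u_*(\theta)$ in the disc. The critical value is holomorphic in $\theta$, so it equals $V(\theta)$ by (4.4).

Move the path in $B_h$ to the horizontal line through $u_*(\theta)$. On this line $\Re S_{uu}<0$, so $\Re S$ has a unique nondegenerate maximum at $u_*(\theta)$. By (4.6) this maximum is at least $V(x)-0.01$. By (4.6) and (4.7), $\Re S\le V(x)-0.09$ on the two connecting segments.

Laplace's method now gives a uniform complete expansion of $B_he^{-V/h}$. The square of its leading coefficient is $1/(8\sqrt{-\det G})$ by [CM, Thm. 2], in the normalization of [S, (D.2)]. This coefficient is even, so averaging preserves it. ∎

## 5. One solid torus

Fix a weight (2.1). Define $p'$ by
$$\prod_{l=1}^s\begin{pmatrix}n_l&-1\\1&0\end{pmatrix}=\pm\begin{pmatrix}p&*\\q&p'\end{pmatrix},$$
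so that $pp'\equiv1\pmod q$. For odd $m$ put
$$\psi_m(t)=\frac i{2q}\bigl(Pt^2-2\pi mt+\pi^2p'm^2\bigr),\qquad \omega_m(t)=(-1)^{\frac{m-1}2}\sin\Bigl(\frac{t-\pi p'm}q\Bigr)e^{\psi_m(t)/h}.$$
Since $r$ is odd, and $p'$ is odd when $q$ is even, we have $\omega_{m+2q}=-e^{-2\pi it/h}\omega_m$. So for $\Im t<0$ and odd $m_0>0$,
$$\Omega_{m_0}(t):=\sum_{m\ge m_0}\omega_m(t)=\frac{\sum_{m_0\le m<m_0+2q}\omega_m(t)}{1+e^{-2\pi it/h}},\tag{5.1}$$
with sums over odd $m$. Let $\rho_h$ be the multiple of $h$ nearest to $\rho$.

**Lemma 5.1.** *There are constants $C_r\simeq2e^{-\pi i\iota r/8}(2\pi qh)^{-1/2}$ such that every even holomorphic function $\varphi$ on $\mathcal R$ satisfies*
$$\sum_{|\theta(a)|\le\rho}w(a)\varphi(\theta(a))=C_r\int_\Gamma\Omega_1(t)\varphi(t)\,dt .$$
*Here $\Gamma$ is any path from $-\rho_h$ to $\rho_h$ through the lower half of $\mathcal R$.*

*Proof.* We use the Weil representation, in the spirit of [J], and extend the color lattice by reflection as in [MWYY]. At $t=\theta(a)$,
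$$(-1)^{a/2}e^{\pi ia(a+2)/(2r)}=i\,e^{-\pi ir/8-\pi i/(2r)}\,e^{it^2/(4h)}.\tag{5.2}$$
We can absorb the even function $e^{i\iota t^2/(4h)}$ into $\varphi$, so we may assume $\iota=0$.

For a function $v$ on colors, let $\tilde v$ be the odd $r$-periodic function on $\mathbb Z$ with $\tilde v(a+1)=v(a)$. Define the tempered distribution
$$v^\sharp=\sum_{n\in\mathbb Z}(-1)^{n-1}\tilde v(n)\,\delta_{nh-\pi}.$$
It is even. Let $\mathcal F$ be the Fourier transform with kernel $(2\pi h)^{-1/2}e^{-itt'/h}$. Poisson summation over each residue class modulo $r$ gives
$$\mathcal Fv^\sharp=(-i)^{r+1}(\mathsf Sv)^\sharp .$$
At $t=nh-\pi$, the function $e^{it^2/(2h)}$ is even and $r$-periodic in $n$. So the square of (5.2) gives
$$(\mathsf Tv)^\sharp=-e^{-\pi ir/4-\pi i/r}e^{it^2/(2h)}v^\sharp .$$

By the composition law for metaplectic operators [Fo, Ch. 4], the product $\prod_l(e^{in_lt^2/(2h)}\mathcal F)$ acts on even distributions, up to an eighth root of unity, by the kernel
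$$(2\pi qh)^{-1/2}\exp\frac{i(pt^2-2tt'+p't'^2)}{2qh}.$$
Apply it to $e_0^\sharp=\sum_{m\text{ odd}}(-1)^{(m-1)/2}(\delta_{\pi m-h}-\delta_{\pi m+h})$. The $m$-th pair gives $2i\,e^{ip'h/(2q)}(2\pi qh)^{-1/2}\omega_m$. Since $\omega_{-m}(t)=\omega_m(-t)$, we obtain
$$w^\sharp=C_r\sum_{m\text{ odd}}\omega_m=C_r\bigl(\Omega_1(t-i0)+\Omega_1(-t-i0)\bigr).$$
By (5.1), both boundary values are smooth near $\pm\rho_h$. So we may pair this identity with $\varphi\,\mathbf 1_{[-\rho_h,\rho_h]}$. The left side gives twice the sum in the lemma, and the right side gives twice $C_r\int_\Gamma\Omega_1\varphi$. ∎

## 6. Networks

A *network* consists of finitely many blocks $b$ and a partition of their slots into *components* $k$ of sizes $\nu_k$. Each component is of one of two kinds:

* *filled*, with a weight $w_k$ of the form (2.1) and length at least 6300;
* *open*, with $w_k=1$.

Let $d_0$ be the number of open components. Put
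$$\mathcal Z=\sum_{\mathbf a}\prod_kw_k(a_k)\prod_bJ(\mathbf a_b),\qquad \Phi(\theta)=\sum_bV(\theta_b)+\sum_k\psi^k(\theta_k).$$
Here $\theta_b$ lists the six angles in block $b$. The function $\psi^k$ is the $\psi_1$ of component $k$ if $k$ is filled, and is $0$ if $k$ is open.

Let $\sigma_k(\theta)$ be the sum of $\kappa_j(\theta_b)$ over the slots $(b,j)$ of $k$. On the closed $\varepsilon$-polydisc, $|\sigma_k-\nu_k|\le10^{-5}\nu_k$. The critical equations of $\Phi$ there are
$$\theta_k=\frac{2\pi}{2P_k+iq_k\sigma_k(\theta)}\quad(k\text{ filled}),\qquad\theta_k=0\quad(k\text{ open}).\tag{6.1}$$
The denominator has modulus at least $6300(1-10^{-5})>2\pi/\varepsilon$. By Brouwer's theorem there is a solution $\theta^*$ with all $|\theta_k^*|<\varepsilon$. For filled $k$ it has $\Im\theta_k^*<0$.

**Theorem 6.1.** *For any such solution, $\Phi''(\theta^*)$ is invertible and*
$$\mathcal Z\simeq e^{-\frac{\pi ir}8\sum_{\rm filled}\iota_k}\,(r/4)^{d_0/2}\,\mathcal A\,e^{\Phi(\theta^*)/h},$$
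*where*
$$\mathcal A=\frac{\prod_bA_0(\theta_b^*)}{\sqrt{\det(-\Phi''(\theta^*))}}\prod_{k\ \rm filled}\frac2{\sqrt{q_k}}\sin\frac{\theta_k^*-\pi p_k'}{q_k}\ \ne0.\tag{6.2}$$

*Proof.* **Step 1: estimates in one variable.** Let $m_{b,j}$ be the majorants in (3.3) based at $\theta_b^*$. For real $|t|\le\rho$,
$$m_{b,j}(t)-m_{b,j}(0)\le t^2\bigl(-0.249+2t^2+4\varepsilon^2\bigr)\le0.\tag{6.3}$$
Put
$$E_k(t)=\sum_{(b,j)\in k}m_{b,j}(t)+\Re\bigl(\psi^k(t)-\psi^k(\theta_k^*)\bigr).$$
For filled $k$, let $\Gamma_k$ go vertically from $-\rho_h$ to height $\Im\theta_k^*$, then horizontally through $\theta_k^*$, then vertically to $\rho_h$. For open $k$, let $\Gamma_k=[-\rho_h,\rho_h]$. We claim that, for small $h$:

* (a) $E_k(t)\le-\frac18\nu_k|t-\theta_k^*|^2$ on the horizontal part of $\Gamma_k$;
* (b) $E_k(t)\le-0.005\,\nu_k$ on the vertical parts;
* (c) $E_k(0)<0.0016$.

Drop the index $k$ and put $\sigma=\sigma_k(\theta^*)$. For an open component read $P=0$. The quadratic polynomial $-\sigma t^2/4+\psi(t)$ is critical at $\theta^*$. So
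$$E(t)=\Pi(t)+2\nu|t^2-\theta^{*2}|^2,\qquad \Pi(t)=-\Re\Bigl[\Bigl(\frac\sigma4-\frac{iP}{2q}\Bigr)(t-\theta^*)^2\Bigr].$$
If $t-\theta^*$ is real, then $\Pi(t)\le-0.249\,\nu|t-\theta^*|^2$. Also $2|t+\theta^*|^2<0.09$. This proves (a). For an open component, (b) is vacuous and $E(0)=0$.

For a filled component, (6.1) gives
$$\delta:=\Pi(0)=\frac{\pi|\Im\theta^*|}{2q}=\frac{\Re\sigma}4|\theta^*|^2 .$$
Hence $E(0)=\delta+2\nu|\theta^*|^4\le(1+10^{-5})\delta\le(1+10^{-5})\pi\varepsilon/2$. This proves (c).

On a vertical segment $\Pi$ is convex in $\Im t$, so it is largest at an endpoint. At the lower endpoint $t-\theta^*$ is real, with modulus at least $0.198$. At the real endpoint $\Pi=\delta-\frac14\rho_h^2\Re\sigma$. Both values are at most $-0.009\nu$. The quartic term is at most $0.004\nu$. This proves (b).

On $\Gamma_k$ the denominator in (5.1) has modulus at least $\frac12$ for small $h$. Indeed, $e^{-2\pi it/h}$ is positive on the vertical parts and tends to zero on the horizontal part. Since $\Re\psi_m=\Re\psi_1+\pi(m-1)\Im t/q$, it follows that on $\Gamma_k$
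$$\Omega_1=O\bigl(e^{\Re\psi_1/h}\bigr),\qquad \Omega_3=O\bigl(e^{(\Re\psi_1+2\pi\Im t/q)/h}\bigr).\tag{6.4}$$

**Step 2: each error is local.** Write $J=J^0+J^1$, where $J^0=\mathbf 1_{[-\rho,\rho]^6}A_he^{V/h}$. Expanding the product gives $\mathcal Z=\sum_{\mathcal B}\mathcal Z_{\mathcal B}$, where $\mathcal B$ is the set of blocks carrying $J^1$. The number of terms is independent of $r$.

Fix $\mathcal B$. Call a component *frozen* if it has a slot in a block of $\mathcal B$, and *free* otherwise. At most $6|\mathcal B|$ components are frozen. Fix their colors.

A free variable occurs only in factors $J^0$. It is therefore restricted to $[-\rho,\rho]$, and the product of the factors $A_he^{V/h}$ is even and holomorphic in it. Apply Lemma 5.1 to every free filled component, with the path $\Gamma_k$.

Put $t_k=\theta_k\in\Gamma_k$ for free $k$, and $t_k=0$ for frozen $k$. Let $t_{b,j}$ be the resulting value at slot $(b,j)$. For $b\notin\mathcal B$, (3.3) and (6.3) show that the factor of block $b$ is
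$$\lesssim\exp\frac1h\Bigl(\Re V(\theta_b^*)+\sum_jm_{b,j}(t_{b,j})\Bigr).\tag{6.5}$$
(It vanishes if one of its frozen angles lies outside $[-\rho,\rho]$.)

For $b\in\mathcal B$, all $t_{b,j}$ are zero. Inequality (3.3) at $\theta=0$ reads $v_8\le\Re V(\theta_b^*)+\sum_jm_{b,j}(0)$. So by Proposition 4.1, the factor of such a block satisfies (6.5) with an extra factor $e^{-\eta/h}$.

Multiply these bounds. For free filled components use (6.4). For the others use $|w_k|\le1$ and $\Re\psi^k=0$ on the real line. The remaining sums have polynomially many terms. By (a), (b) and (c),
$$\mathcal Z_{\mathcal B}\lesssim\exp\frac1h\Bigl(\Re\Phi(\theta^*)-\eta|\mathcal B|+\sum_{k\ \rm frozen}E_k(0)\Bigr)\le\exp\frac1h\Bigl(\Re\Phi(\theta^*)-0.0004\,|\mathcal B|\Bigr),$$
because $\eta-6\cdot0.0016=0.0004$. Thus every term with $\mathcal B\ne\emptyset$ is exponentially smaller than $e^{\Re\Phi(\theta^*)/h}$, whatever the size of the network.

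**Step 3: the main term.** In $\mathcal Z_\emptyset$ all components are free, and
$$\Re\Phi(\theta)\le\Re\Phi(\theta^*)+\sum_kE_k(\theta_k).$$
Write $\Omega_1=\omega_1+\Omega_3$. By (a), (b) and (6.4), the vertical segments and all terms containing an $\Omega_3$ are exponentially smaller than $e^{\Re\Phi(\theta^*)/h}$. What remains is the integral over the horizontal segments, summed over the open colors, of
$$\prod_{k\ \rm filled}C_{r,k}\sin\Bigl(\frac{\theta_k-\pi p_k'}{q_k}\Bigr)\prod_bA_h(\theta_b)\;e^{\Phi(\theta)/h}.$$

By (a), $\Re\Phi$ has a unique maximum on this domain, at the critical point $\theta^*$, and $\Re\Phi''(\theta^*)$ is negative definite. In particular $\Phi''(\theta^*)$ is invertible.

The $n$-th derivatives of the integrand are $O(h^{-n/2})$ times its maximum, and they are exponentially smaller at the boundary. So Euler–Maclaurin summation replaces each open sum, which has mesh $2h$, by $(2h)^{-1}\int$, to all orders in $h$. Laplace's method now gives the stated expansion. The sines in (6.2) are nonzero because $\Im\theta_k^*\neq0$. ∎

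## 7. Geometry

Thurston's Dehn filling theorem provides a deformation neighborhood that depends on $N$. We need one of uniform size. The matrices below follow the Gram matrix description of a block in [WY2]. Write $H$ for logarithmic holonomy.

**Lemma 7.1.** *Every $N$ has an ideal triangulation with a holomorphic family of positively oriented solutions of the edge equations, parametrized by $|\theta_k|<\varepsilon$. The solution at $\theta=0$ is complete, and $H(\mu_k)=2i\theta_k$.*

*Proof.* Consider one block. Center a regular ideal octahedron $O$ at the origin of the ball. Let $O'$ be its image under complex conjugation of $\mathbb{CP}^1$. The four gluing faces of $O$ have outward unit normals $\mathbf n_1,\dots,\mathbf n_4$ in Minkowski space. These have time component $1/\sqrt2$ and Gram matrix $G_0$. View them as Hermitian matrices of determinant $-1$.

The gluing map of face $s$ is reflection in that face followed by conjugation. It is represented by
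$$X_s^0=i\begin{pmatrix}0&1\\-1&0\end{pmatrix}\mathbf n_s\in SL_2(\mathbb C).$$
These matrices have Gram matrix $G_0$ for the quadratic form $\det$, and $\|X_s^0\|<2$. For $s\ne t$, the sum $X_s^0+X_t^0$ has rank one and norm $2\sqrt2$. Its kernel is the common vertex of faces $s$ and $t$.

Let $R=(GG_0^{-1})^{1/2}$, defined by the binomial series. Then $\|R-I\|<10^{-6}$ and $RG_0R^T=G$. So the matrices $X_s=\sum_tR_{st}X_t^0$ have Gram matrix $G$, and $\|X_s-X_s^0\|<4\cdot10^{-6}$. If $\theta_j$ is the angle in position $st$, then
$$\det(X_t+xX_s)=1-2x\cos\theta_j+x^2 .$$
Define new vertices of $O$ and $O'$ by
$$z_{st}=\ker\bigl(X_t+e^{\pm i\theta_j}X_s\bigr),\qquad z_{st}'=X_sz_{st}=X_tz_{st}.$$
The $X_s$ glue the deformed octahedra. The meridian of the slot has holonomy $X_s^{-1}X_t$, with eigenvalue $-e^{\pm i\theta_j}$ on the line $z_{st}$. Choose the sign so that the oriented meridian has logarithmic holonomy $2i\theta_j$.

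The matrix defining $z_{st}$ is within $0.0021$ of $X_s^0+X_t^0$. So $z_{st}$ moves on the unit sphere by chordal distance at most $2\cdot0.0021/(2\sqrt2)<0.0015$. Since $\|X_s\|^2<4$, the point $z_{st}'$ moves by less than $0.01$.

Cut each octahedron into four tetrahedra around a diagonal. In the Klein model each undeformed tetrahedron contains a Euclidean ball of radius $1/4$. So its vertices never become coplanar, and it stays positively oriented.

The edge equations at the diagonals hold by construction. Every other edge $e$ lies in a thrice-punctured sphere. Let $y_e+\pi i$ and $y_e'+\pi i$ be the sums of the logarithmic shapes at $e$ on the two sides of this sphere. Each puncture meets two of the sphere's three edges, say $e$ and $e'$. The logarithmic holonomy of its meridian is $\pm(y_e+y_{e'})$ on one side and $\mp(y_e'+y_{e'}')$ on the other. Both equal $2i\theta_k$. Hence the three numbers $y_e+y_e'$ have pairwise sums zero, so they vanish. These are the remaining edge equations. ∎

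### Proof of Theorem A

Take the network of $N$, with the unfilled cusps open, and put $\mathcal V=\sum_bV(\theta_b)$. For small positive angles, the longitude holonomy is [WY1, §2.4; S, §4.1]
$$H(\lambda_k)=2\partial_k\mathcal V+i\iota_k\theta_k.\tag{7.1}$$
By the identity theorem, this holds throughout the family of Lemma 7.1. For filled $k$ it gives
$$p_kH(\mu_k)+q_kH(\lambda_k)-2\pi i=2q_k\,\partial_k\Phi.\tag{7.2}$$
So $\theta^*$ is a positively oriented solution of the Dehn filling equations, complete at the unfilled cusps. It defines the complete hyperbolic structure of $M$ [T, Ch. 4].

The core curve $\gamma_k=\frac{p_kp_k'-1}{q_k}\mu_k+p_k'\lambda_k$ has
$$H(\gamma_k)=2i(\pi p_k'-\theta_k^*)/q_k.\tag{7.3}$$
Let $\Psi$ be the Neumann–Zagier potential, determined by $\partial\Psi/\partial H(\mu_k)=H(\lambda_k)/2$ and $\Psi(0)=i(\operatorname{Vol}(N)+i\operatorname{CS}(N))$. Here $\operatorname{Vol}(N)=2cv_8$ and $\operatorname{CS}(N)\equiv\frac{\pi^2}2\sum\iota_k \pmod{\pi^2}$ [WY1]. The formula of [NZ, Y] is
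$$\operatorname{Vol}(M)+i\operatorname{CS}(M)\equiv\frac\Psi i-\sum_{k\ \rm filled}\Bigl(\frac{H(\mu_k)H(\lambda_k)}{4i}-\frac\pi2H(\gamma_k)\Bigr)\pmod{i\pi^2}.$$
For partial fillings we use only its real part. The formula is usually stated near the complete structure. It holds at every filling point of our family, because Neumann's simplicial formula [N, §14] expresses $\operatorname{Vol}+i\operatorname{CS}-\frac\pi2\sum H(\gamma_k)$ at all these points by one holomorphic function of the shapes.

By (7.1),
$$\frac\Psi i-\sum_k\frac{H(\mu_k)H(\lambda_k)}{4i}=i\operatorname{CS}(N)+2\mathcal V-\sum_k\theta_k\partial_k\mathcal V .$$
At $\theta^*$ we have $\partial_k\mathcal V=-i(P_k\theta_k^*-\pi)/q_k$ for filled $k$. Together with (7.3) this gives
$$\operatorname{Vol}(M)+i\operatorname{CS}(M)\equiv2\Phi(\theta^*)-\frac{i\pi^2}2\sum_k\iota_k\pmod{i\pi^2}.\tag{7.4}$$

*Closed fillings.* Formula (2.2), Theorem 6.1 and (7.4) give the expansion in part 1, since $e^{i\pi^2/(2h)}$ is an eighth root of unity.

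It remains to identify $|\mathcal A|$. By Lemma 7.1, the holonomy of $M$ restricts to the distinguished component of the character variety of $N$. If $N$ has $d$ cusps, [WY2, Thm. 1.4] then gives
$$\operatorname{Tor}(M)=\pm2^{3c-2d}\det\Bigl(\frac{\partial H(p_k\mu_k+q_k\lambda_k)}{\partial H(\mu_l)}\Bigr)\prod_b\sqrt{\det G(\theta_b^*)}\ \prod_k\sinh^{-2}\frac{H(\gamma_k)}2 .$$
By (7.2), the Jacobian matrix is $(-iq_k\partial_k\partial_l\Phi)$. Comparing with (6.2) and (7.3), and using $A_0^2=1/(8\sqrt{-\det G})$, we get $|\mathcal A|^2|\operatorname{Tor}(M)|=1$.

*Partial fillings.* Expand the square in (2.3). The result is the state sum of a network with two copies of each block and of each filled component. The two copies share the $d_0$ open components. The second copy has weights $\overline{w_k}$. These are the weights (2.1) for $(-p_k,q_k,-\iota_k)$, so the lengths are unchanged.

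The phase of the second copy is $\overline{\Phi(-\bar\theta)}$. So $(\theta^*,-\overline{\theta^*})$ is a critical point of the doubled network, with critical value $2\Re\Phi(\theta^*)=\operatorname{Vol}(M)$. Theorem 6.1 and $TV_r\ge0$ give part 2. ∎

### Proof of Theorem B

Let the $c$ tetrahedra be the blocks and the $d$ edges the components. Fill each component with $(p,q,\iota)=(0,1,0)$. Then $w=\mathsf Se_0=[a+1]/D_r$, we have $p'=0$, and the length equals the valence. By (2.4),
$$|TV_r(M)|=D_r^{d-c}|\mathcal Z|,\qquad d-c=\chi(M),\qquad D_r\simeq r^{3/2}/4\pi .$$

The map in (6.1) preserves the set $-i[0,\varepsilon]^d$, since the $\kappa_j$ are real there. So we may take $\theta^*=-il$, with $l_k>0$ and $l_k\sigma_k=2\pi$.

For one tetrahedron, $G(-il)$ is the Gram matrix in the edge lengths $l_j$. The law of cosines for dihedral angles in terms of lengths is the same cofactor expression as that for lengths in terms of angles [WY2, §2.3]. It therefore gives the angles $\phi_j=l_j\kappa_j(-il)$. These lie in $(0,\pi)$, so a hyperideal tetrahedron with these lengths and angles exists [LY, §4].

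The equations $l_k\sigma_k=2\pi$ say that the angles around each edge sum to $2\pi$. So these tetrahedra glue to the hyperbolic structure of $M$.

By Schläfli's formula, $\operatorname{Vol}+\frac12\sum\phi_jl_j$ has differential $\frac12\sum\phi_j\,dl_j$. So does $V(-il)$. Both tend to $v_8$ as $l\to0$, so they are equal. Since $\psi^k(-il_k)=-\pi l_k$, we get $\Phi(\theta^*)=\operatorname{Vol}(M)$.

Let $\Theta_k(l)$ be the angle sum at edge $k$. Then $-\Phi''=\frac12\partial\Theta/\partial l$. By [WY2, Thm. 1.6(3)],
$$|\operatorname{Tor}(DM)|=2^{3c-3d}\,\Bigl|\det\frac{\partial\Theta}{\partial l}\Bigr|\prod_b|\det G(\theta_b^*)|^{1/2}\prod_k\sinh^{-2}l_k .$$
By (6.2) this equals $|\mathcal A|^{-2}$. Theorem 6.1 completes the proof. ∎

### Proof of Corollary C

1. A slope with $q\ge1$ has length at least $\nu_k$.

2. A lifted triangulation has the same valences, so Theorem B applies to covers. Removing the doubled edges from $DM$ gives a fundamental shadow link complement, with one block for each tetrahedron and with the valences as the $\nu_k$. The slopes that recover $DM$ have $q=1$, so part 1 applies.

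   Now take a one-edge manifold with at least 1050 tetrahedra [FMP]. It has positive first Betti number, hence covers of every degree. The volume lost in the filling is positive and is multiplied by the degree. The injectivity radius does not decrease in covers.

3. The complement of an octahedral fully augmented link is a fundamental shadow link complement [WY1, §6; IMP]. On a crossing circle cusp there are orthogonal vectors $\mathbf s,\mathbf w$ such that the longitude is $2\mathbf s$ and the slope producing $n$ crossings is $\mathbf w\pm n\mathbf s$ [FP, §2]. Every slope has length at least 1 in our normalization. So this slope has length at least $n/2$.

4. We use the model of [PR], in which the gluing is connected with probability tending to 1. For fixed $v$, the expected number of edges of valence $v$ passing through $v$ distinct tetrahedra is asymptotic to $\frac{(12n)^v}{2v}(12n)^{-v}=\frac1{2v}$. A bounded configuration of edges that uses a tetrahedron twice involves more face gluings than tetrahedra, so it contributes $O(1/n)$.

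   Hence the joint factorial moments of the numbers of edges of valence $v<6300$ converge to those of independent Poisson variables with means $1/(2v)$. The probability that there is no such edge tends to $\exp\bigl(-\sum_{v<6300}\frac1{2v}\bigr)>0.009$. Apply Theorem B. ∎
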